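\documentclass[12pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathcal H}
\newcommand{\FF}{\mathcal F}
\newcommand{\KK}{\mathcal K}
\newcommand{\WW}{\mathcal W}
\newcommand{\BB}{\mathfrak B}
\newcommand{\mm}{\mathfrak m}
\newcommand{\ua}{{\underline a}}
\newcommand{\eps}{\varepsilon}
\newcommand{\at}{{\rm at}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Reg}{Reg}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}

\begin{document}
\title{An Interacting Infrared Fixed Point\\ in the Spin Boson Model}
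\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a finite quantum system whose degenerate lowest level is coupled, by
non-commuting matrices, to massless bosons with spectral density $\omega^s$. The main
example is a spin coupled isotropically to three fields, the Bose--Kondo model.
For $s<1$ close to one and every small nonzero coupling constant we prove that the
zero temperature correlation functions have a scaling limit. The limit is not Gaussian.
It is scale covariant with dimension exactly $(1-s)/2$, and it does not depend on the
coupling constant, the ultraviolet cutoff or the excited levels.
In the infrared critical case $s=1$ the correlations decay logarithmically, with a universal
constant. In both cases the Hamiltonian has no ground state.
By a non-perturbative argument we show that this critical phase gives way to a localized phase
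at large coupling, and that it is absent at every coupling if $s$ is small or the spin is large.
The construction uses a renormalization transformation which has an attracting nontrivial
fixed point.
\end{abstract}

\section{Introduction}

The infrared behavior of a finite quantum system coupled weakly and linearly to massless bosons
is governed by two data. One is the exponent $s$ in the spectral density $\omega^s$ of the
bosons. The other is the compression $T$ of the coupling matrices to the lowest level of the
system. For $s>1$ the interaction becomes weak at low energies and there is a ground state
\cite{BFS98,G00}. The value $s=1$ is the one found in quantum electrodynamics. For this value
Hasler and Herbst \cite{HH11} proved that the two-level spin boson model has a ground state, which
is analytic in the coupling constant. Their model has $T=0$, and a symmetry removes the one term
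that renormalization does not shrink. The result was reproved in \cite{BBKM17} and made
non-perturbative in \cite{HHS21}. At large coupling the ground state is lost \cite{Sp89,BHKP25}.
If instead $T$ is a nonzero number, the field acquires a classical part and leaves Fock space
\cite{DG04}.

This paper treats the case in which the marginal term is present and cannot be removed by a shift
of the field. The lowest level is degenerate by symmetry, and the components of $T$ do not commute.
For a spin coupled isotropically to three fields this is the Bose--Kondo model. It describes a magnetic
impurity in a quantum critical magnet, and it is the local problem behind the spin fluid of Sachdev and
Ye \cite{SY93}. On the basis of an expansion in $1-s$, it was predicted in
\cite{SS99,Se00,SBV99} that for $s<1$ the spin is neither screened nor frozen. It should be
driven, without any tuning, to an interacting fixed point at which its correlations decay like
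$t^{-(1-s)}$. For $s=1$ a logarithmic flow to weak coupling is expected, see also \cite{CN03}.
More recently, numerical work \cite{GWDV12,WV23} and expansions for large spin \cite{CKMR22,Na22}
indicated that the fixed point collides with a second one and disappears when $s$ is lowered. For
spin $1/2$ this happens near $s=0.76$. Beyond that point the spin should be localized at every coupling.
We know of no earlier proof of any of these statements.

Our main result is the construction of the critical phase. For $s$ close to one and all small
nonzero couplings, every rescaled correlation function converges to a universal, scale covariant
limit, and the limit is not Gaussian. For $s=1$ we obtain the exact logarithmic asymptotics.

Our second result requires no small coupling. For the isotropic spin and every $s<1$ there is a
spontaneous moment at large coupling. If $s$ is small or the spin is large, there is one at every
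nonzero coupling. Together, the two theorems show that each of the predicted regimes occurs.

We now describe the proofs. As in the numerical renormalization group \cite{Wi75} and in iterated
perturbation theory \cite{Pi03,BBKM17}, we add the bosons one frequency shell at a time. For $s<1$ the
new shell is not small in norm compared with the gap, and the ratio diverges like a power. It is
small only because the matrix elements of the coupling between low-lying states decay at the
compensating rate. We therefore renormalize the coupling operator at each step. Schur's
lemma keeps the lowest level from splitting, as in \cite{HL25}. To compare models that live
on different Hilbert spaces we pass to a sequence of matrix valued kernels, which are operator valued
Boolean cumulants in the sense of \cite{SW97}. On these kernels one step is an analytic map of a fixed
Banach space. It is bounded by a scalar problem with positive Wick contractions, so no diagrams have to be
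counted. The map has an attracting fixed point at distance of order $1-s$ from the free one.

Non-Gaussian fixed points with a small parameter have been constructed for Euclidean field theories
\cite{GK85,BMS03,GMR21}, and a hierarchical Kondo model was analyzed in \cite{BGJ15}. The final
contraction argument below is of the kind used in those constructions. The proof of localization combines an
infrared bound with a sum rule, following \cite{FSS76,DLS78} and, for one coupling matrix, \cite{SD85}.
Here the sum rule comes from rotating the spin together with the fast bosons only.

\section{Model and Statement of Results}
\label{sec:mod}

Let $\FF$ be the bosonic Fock space over $L^2((0,\infty);\C^m)$, with vacuum $\Omega$ and annihilation
operators $a_b(\omega)$, $b=1,\dots,m$. We set $H_f=d\Gamma(\omega)$, and
$\phi_b(u)=a_b^*(u)+a_b(u)$ for real $u\in L^2(0,\infty)$. Models over $L^2(\R^3)$, such as that of
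\cite{HH11}, take this form once the uncoupled modes are discarded.
On $\HH=\HH_\at\otimes\FF$, with $\dim\HH_\at<\infty$, we consider
\begin{equation}\label{eq:H}
H_\lambda=H_\at\otimes1+1\otimes H_f+\lambda\sum_{b=1}^m A_b\otimes\phi_b(v),\qquad\lambda\in\R .
\end{equation}
We abbreviate the sum by $A\cdot\phi(v)$.

A compact group $\Gamma$ acts unitarily on $\HH_\at$ and orthogonally on $\R^m$. It therefore acts on $\HH$, by
unitaries $U(\gamma)$. An $m$-tuple $X$ of operators is called covariant if
$\sum_bX_b\otimes e_b$ is fixed by $\Gamma$, where $e_b$ is the standard basis of $\R^m$. We make two
assumptions.

\medskip\noindent
(S) \ $H_\at\ge0$ is invariant, and $V=\ker H_\at$ is irreducible, of dimension $d$. The $A_b$ are
self-adjoint and form a covariant tuple. Their compressions $T_b$ to $V$ do not all commute. Every
covariant $m$-tuple of operators on $V$ is a complex multiple of $T$.

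\medskip\noindent
(F) \ $v(\omega)=\omega^{s/2}f(\omega)$ with $0<s\le1$, $f\ge0$, $\lim_{\omega\to0}f(\omega)=1$ and $v\in L^2$.

\medskip\noindent
Under (F), $H_\lambda$ is self-adjoint on the domain of $H_f$ and bounded below. We put
$$
\eps:=1-s,\qquad E:=\inf\spec H_\lambda .
$$
By Schur's lemma we can rescale $\lambda$ so that $\sum_bT_b^2=1$. By (S) we have $\tr T_b=0$, and there
is a number $\kappa$ with
\begin{equation}\label{eq:kappa}
\sum_bT_bT_aT_b=(1-\kappa)T_a,\qquad\text{namely}\qquad
\kappa=\frac1{2d}\sum_{a,b}\tr|[T_a,T_b]|^2>0 .
\end{equation}
The \emph{isotropic spin $j$} is the example $\Gamma=SU(2)$, $\HH_\at=\C^{2j+1}$, $H_\at=0$ and
$A_b=\Sigma_b/\sqrt{j(j+1)}$, where $\Sigma_1,\Sigma_2,\Sigma_3$ are the spin matrices and $j\geq1/2$. It has
$\kappa=1/(j(j+1))$. Other examples are the two-bath model $A=(\sigma_x,\sigma_y)/\sqrt2$, with
$\kappa=1$, and the generators of $SU(d)$ in the defining representation.

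Since there will be no ground state, we define zero temperature quantities through
\emph{minimizing sequences}. These are sequences of unit vectors $\psi_l$ with
$\langle\psi_l,H_\lambda\psi_l\rangle\to E$. The \emph{spontaneous moment} $\mm$ is the supremum of
$\limsup_l|\langle\psi_l,A\psi_l\rangle|$ over all minimizing sequences. For a word
$\ua=(a_1,\dots,a_k)$ and $\tau\in(0,\infty)^{k-1}$ let
\begin{equation}\label{eq:O}
O_\ua(\tau):=\int_\Gamma U(\gamma)\,A_{a_1}e^{-\tau_1(H_\lambda-E)}A_{a_2}\cdots
e^{-\tau_{k-1}(H_\lambda-E)}A_{a_k}\,U(\gamma)^*\,d\gamma .
\end{equation}
The main result of this paper is the following theorem.

\begin{theorem}\label{thm:main}
Assume (S) and (F). There is an $\eps_0>0$, depending only on $T$, such that for
$0\le\eps\le\eps_0$ there is a $\lambda_0>0$ for which the following holds whenever $0<|\lambda|<\lambda_0$.
\begin{itemize}
\item[(i)] $E$ is not an eigenvalue, and $\mm=0$. The limits
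$W_\ua(\tau):=\lim_l\langle\psi_l,O_\ua(\tau)\psi_l\rangle$ exist and are the same for all minimizing
sequences.
\item[(ii)] Let $s<1$. For every word $\ua$ of length $k$ the limit
$$
W^*_\ua(\tau):=\lim_{R\to\infty}|\lambda|^kR^{k\eps/2}\,W_\ua(R\tau)
$$
exists locally uniformly in $\tau$. It satisfies $W^*_\ua(c\tau)=c^{-k\eps/2}W^*_\ua(\tau)$ for all $c>0$.
It is determined by $s$ and $T$, and does not otherwise depend on $\lambda$, $f$, $H_\at$ or $A$. Moreover
\begin{equation}\label{eq:epszero}
\lim_{\eps\to0}\,(2\kappa/\eps)^{k/2}\,W^*_\ua(\tau)=d^{-1}\tr(T_{a_1}\cdots T_{a_k}),
\end{equation}
and the four-point function of $W^*$ violates Wick's rule.
\item[(iii)] Let $s=1$. Then, locally uniformly in $\tau$,
$$
\lim_{R\to\infty}(2\kappa\lambda^2\log R)^{k/2}\,W_\ua(R\tau)=d^{-1}\tr(T_{a_1}\cdots T_{a_k}).
$$
\item[(iv)] Let $s<1$, and let $e\in\R^m$ satisfy $e\cdot T\ne0$. There are $c,C>0$ such that for small $h>0$
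$$
c\,h^{2/(1+s)}\le E-\inf\spec(H_\lambda-h\,e\cdot A)\le C\,h^{2/(1+s)} .
$$
\end{itemize}
\end{theorem}

\begin{corollary}
In the setting of Theorem \ref{thm:main}, the autocorrelation $G(t)=\sum_aW_{aa}(t)$ satisfies, as $t\to\infty$,
$$
G(t)\sim\frac{c_s}{\lambda^2\,t^{1-s}}\quad(s<1),\qquad\qquad
G(t)\sim\frac1{2\kappa\lambda^2\log t}\quad(s=1).
$$
The constant $c_s>0$ depends only on $s$ and $T$, and $c_s\sim(1-s)/(2\kappa)$ as $s\to1$.
\end{corollary}

The next theorem shows that neither smallness condition in Theorem \ref{thm:main} can be dropped.

\begin{theorem}\label{thm:loc}
Consider the isotropic spin $j$. Assume (F) with $s<1$ and $f$ non-increasing.
\begin{itemize}
\item[(i)] We have $\mm>0$ for all sufficiently large $|\lambda|$.
\item[(ii)] Let $q=s/(1-s)^2$. If $64q^2+72q<j(j+1)$, then $\mm>0$ for every $\lambda\neq0$.
\end{itemize}
\end{theorem}

\begin{remark}
For $s<1$ close to one the isotropic spin thus has a phase transition in $\lambda$. The condition in (ii) holds for
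every $j$ if $s\le1/100$, and for every $s<1$ if $j$ is large. The thresholds in both theorems are far from the
predicted ones, and we do not study the transition itself. The limit $W^*$ is expected to be covariant under
all M\"obius transformations of the time axis. We prove this only for translations and dilations.
\end{remark}

Theorem \ref{thm:loc} is proved in Section \ref{sec:loc}, which is independent of the later sections.
Section \ref{sec:op} defines the renormalization transformation on operators, and Section \ref{sec:ker}
defines it on kernels. In Section \ref{sec:flow} we start the iteration and prove its convergence. In Section
\ref{sec:ir} we remove the infrared cutoff. Section \ref{sec:proof} contains the proof of Theorem
\ref{thm:main}. Two elementary estimates are collected in the Appendix.

Conjugation with $(-1)^{d\Gamma(1)}$ changes the sign of $\lambda$, so we assume $\lambda>0$. For $\sigma>0$, let
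$H^{(\sigma)}$ be the operator \eqref{eq:H} restricted to the modes $\omega>\sigma$, and let
$E^{(\sigma)}$ be the bottom of its spectrum. By \eqref{eq:A1}, $E^{(\sigma)}\to E$ as $\sigma\to0$.

\section{Localization}
\label{sec:loc}

In this section we assume the hypotheses of Theorem \ref{thm:loc}. Put
$$
w(k):=\lambda^2\int_0^k\frac{v(\omega)^2}{\omega}\,d\omega .
$$
Since $f$ is non-increasing, $kw'(k)=\lambda^2v(k)^2\le sw(k)$. Hence $w(k)/k^s$ is non-increasing.

A Pauli--Fierz Hamiltonian with a finite dimensional small system, a square integrable coupling and a positive
boson mass has a ground state at every coupling \cite[Theorem 4.1]{DG99}. This applies to $H^{(\sigma)}$, because
after adding uncoupled modes its dispersion becomes $(p^2+\sigma^2)^{1/2}$ on $\R^3$. Let $\Psi$ be a
normalized ground state and $L=H^{(\sigma)}-E^{(\sigma)}$. Let $\mu_\sigma$ be the sum over $b$ of the spectral
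measures of $L$ in the vectors $T_b\Psi$. It is a probability measure on $[0,\infty)$.

\begin{lemma}\label{lem:IR}
For $k>\sigma$ we have
$\displaystyle\int\frac{2x}{x^2+k^2}\,d\mu_\sigma(x)\le\frac3{w(k)-w(\sigma)}$.
\end{lemma}

\begin{proof}
Fix $b$ and drop it from the notation. For symmetric operators $X,Y$ put
$$
(X,Y):=2\re\langle X\Psi,L(L^2+k^2)^{-1}Y\Psi\rangle .
$$
Let $\xi=\omega^{-2}v\,1_{(\sigma,k)}$, $\tilde\xi=\xi/(\omega^2+k^2)$, and
$I=\int_\sigma^kv^2\omega^{-1}(\omega^2+k^2)^{-1}d\omega$. Commuting $L$ through the field operator once,
and then a second time, gives
$$
L\phi(\tilde\xi)\Psi=\big(a^*(\omega\tilde\xi)-a(\omega\tilde\xi)\big)\Psi,\qquad
(L^2+k^2)\phi(\tilde\xi)\Psi=\big(\phi(\xi)+2\lambda I\,T\big)\Psi .
$$
Therefore $(X,\phi(\xi)+2\lambda IT)=\langle\Psi,[X,a^*(\omega\tilde\xi)-a(\omega\tilde\xi)]\Psi\rangle$.
The right side is $0$ for $X=T$, and it is $2\langle\xi,\omega\tilde\xi\rangle$ for $X=\phi(\xi)$. It follows that
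$$
(\phi(\xi),\phi(\xi))=2\langle\xi,\omega\tilde\xi\rangle+4\lambda^2I^2\,(T,T).
$$
On the other hand,
$(\phi(\xi),\phi(\xi))\le2k^{-2}\langle\phi(\xi)\Psi,L\phi(\xi)\Psi\rangle=2k^{-2}\langle\xi,\omega\xi\rangle$.
Since $k^{-2}\langle\xi,\omega\xi\rangle-\langle\xi,\omega\tilde\xi\rangle=I/k^2$, we obtain
$(T,T)\le(2\lambda^2k^2I)^{-1}\le(w(k)-w(\sigma))^{-1}$. Now sum over $b$.
\end{proof}

\begin{lemma}\label{lem:tail}
Let $k>\sigma$ and $n_k:=\lambda^2\int_k^\infty v^2\omega^{-2}d\omega$. Then
$$
j(j+1)\,\mu_\sigma((k,\infty))\le2n_k^2+4n_k+
\frac{4\lambda^2}{k}\int_\sigma^kv(\omega)^2\int\frac{d\mu_\sigma(x)}{x+\omega}\,d\omega .
$$
\end{lemma}

\begin{proof}
Let $N$ and $\Lambda_b$ be the number and the angular momentum of the bosons with $\omega>k$. The bosons have spin one, so
$\sum_b\Lambda_b^2\le N(N+1)$. The pull-through formulas \cite{G00} read
\begin{align*}
a_b(\omega)\Psi&=-\lambda v(\omega)(L+\omega)^{-1}T_b\Psi,\\
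a_b(\omega)a_c(\omega')\Psi&=-\lambda(L+\omega+\omega')^{-1}
\big(v(\omega)T_ba_c(\omega')+v(\omega')T_ca_b(\omega)\big)\Psi .
\end{align*}
The $\ell^2$-norms of the left sides in the indices are therefore at most $\lambda v(\omega)/\omega$ and
$\lambda^2v(\omega)v(\omega')/(\omega\omega')$. Thus $\langle N\rangle\le n_k$ and $\langle N(N-1)\rangle\le n_k^2$
in the state $\Psi$. This gives $\sum_b\|\Lambda_b\Psi\|^2\le n_k^2+2n_k$.

Let $J_b=\Sigma_b+\Lambda_b$ and $\phi^<=\phi(v1_{(\sigma,k)})$. The unitary $e^{i\theta J_b}$ commutes with
$L-\lambda T\cdot\phi^<$. In the remaining term it rotates $T$ and leaves $\phi^<$ fixed. Hence
$$
\sum_\pm\|L^{1/2}(e^{\pm i\theta J_b}-1)\Psi\|^2
=2(\cos\theta-1)\,\lambda\sum_{c\ne b}\langle\Psi,T_c\phi_c^<\Psi\rangle .
$$
Divide by $2\theta^2$, let $\theta\to0$ and sum over $b$. With the first pull-through formula this gives
$$
\sum_b\|L^{1/2}J_b\Psi\|^2\le-\lambda\langle\Psi,T\cdot\phi^<\Psi\rangle
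=2\lambda^2\int_\sigma^kv(\omega)^2\int\frac{d\mu_\sigma(x)}{x+\omega}\,d\omega .
$$
The lemma follows from
$\|1_{(k,\infty)}(L)\Sigma_b\Psi\|^2\le2\|\Lambda_b\Psi\|^2+2k^{-1}\|L^{1/2}J_b\Psi\|^2$.
\end{proof}

\noindent{\it Proof of Theorem \ref{thm:loc}.}
Suppose $\mm=0$. Let $\mu$ be a weak limit of $\mu_\sigma$ on $[0,\infty]$ along a sequence $\sigma\to0$.

We claim that $p:=\mu(\{0\})=0$. Suppose $p>0$, let $\delta>0$, and put $\Pi=1_{[0,\delta]}(L)$. For small $\sigma$ in
the sequence there is a $b$ with $\|\Pi T_b\Psi\|^2\ge p/6$. Since $\Psi=\Pi\Psi$, there is a unit vector
$\psi=\Pi\psi$ with $|\langle\psi,T_b\psi\rangle|^2\ge p/7$. The energy of $\psi\otimes\Omega$ is at most
$E^{(\sigma)}+\delta$. Letting $\sigma,\delta\to0$ gives $\mm>0$, a contradiction.

By Lemma \ref{lem:IR}, $\chi(k):=\int2x(x^2+k^2)^{-1}d\mu(x)\le3/w(k)$. We integrate this bound and use that
$\mu$ has no atom at zero:
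$$
\frac\pi2\,\mu([0,k])\le\int_0^k\chi(k')\,dk'\le\frac{3k}{\eps w(k)} .
$$
Hence $\mu([0,k])\le2k/(\eps w(k))$, and
$$
\int\frac{d\mu(x)}{x+\omega}\le\frac{\mu([0,\omega])}\omega+\chi(\omega)\le\frac5{\eps w(\omega)} .
$$
The function $w(k)/k$ decreases from $\infty$ to $0$. Choose $k$ with $\eps w(k)=4k$. Then
$\mu((k,\infty])\ge1/2$, and Lemma \ref{lem:tail} gives in the limit, by dominated convergence,
\begin{equation}\label{eq:contra}
\frac{j(j+1)}2\le2n_k^2+4n_k+\frac{20}{\eps k}\int_0^k\frac{\omega w'(\omega)}{w(\omega)}\,d\omega .
\end{equation}
We have $n_k=\int_k^\infty w'(\omega)\omega^{-1}d\omega\le sw(k)/(\eps k)=4q$. The last term of \eqref{eq:contra} is at most
$20s/\eps\le20q$. So \eqref{eq:contra} implies $j(j+1)\le64q^2+72q$, which proves (ii).

For (i) let $\lambda\to\infty$, so that $k\to\infty$. Then $n_k\le4(w(\infty)-w(k))/(\eps w(k))\to0$. The function
$\omega w'/w$ is independent of $\lambda$ and integrable, since $v\in L^2$. The right side of
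\eqref{eq:contra} therefore tends to zero, which is impossible.
\qed

\section{Renormalization Transformation: Operators}
\label{sec:op}

Let $B\ge8$ be the absolute constant chosen in the proof of Proposition \ref{prop:ker}. We fix $\rho>0$ with
\begin{equation}\label{eq:rho}
B\rho^{1/4}\le1,\qquad(3\rho)^{1/8}\le1/24,
\end{equation}
and put $\ell=\log(1/\rho)$. In Sections \ref{sec:op} and \ref{sec:ker}, constants depend only on $T$ and $\rho$.

\begin{definition}\label{def:sys}
A \emph{system} consists of a Hilbert space $\KK$ with a unitary representation of $\Gamma$, an invariant self-adjoint operator
$H\ge0$, a covariant tuple $S$ of bounded self-adjoint operators, and an equivariant isometry
$\iota:V\to\KK$. With $P=\iota\iota^*$ and $h=1+H$, we require
$$
H\iota=0,\qquad H\ge\tfrac12P^\perp,\qquad\iota^*S_b\iota=T_b,\qquad\|h^{-1/8}S_bh^{-1/8}\|\le2 .
$$
\end{definition}

No bound on $\|S_b\|$ is imposed. Let $\FF_\rho$ be the Fock space over $L^2((\rho,1);\C^m)$ and $H_\rho$ its
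free Hamiltonian. For a system and a non-negative $\nu\in L^1(\rho,1)$ we define, on $\KK\otimes\FF_\rho$,
$$
H^0=H\otimes1+1\otimes H_\rho,\qquad\widehat H=H^0+S\cdot\phi(\sqrt\nu).
$$
We write $\|\nu\|$ for the $L^1$-norm, $\iota_0\xi=\iota\xi\otimes\Omega$, and
$\Omega^*:\KK\otimes\FF_\rho\to\KK$ for the vacuum component. Let
$$
\mathbb D=\{w\in\C:\re w>-\rho/2,\ |w|>\rho/16\}.
$$

\begin{lemma}\label{lem:step}
There is a $\nu_0>0$ such that the following holds for every system and for $\|\nu\|<\nu_0$. The number
$e=\inf\spec\widehat H$ is an eigenvalue. Let $P'$ be its projection. There are real numbers $Z,\eta$ such that
$\iota_0^*P'\iota_0=Z$, and such that $\iota'=Z^{-1/2}P'\iota_0$ satisfies $\iota'^*S\iota'=\eta T$. Moreover,
\begin{itemize}
\item[(a)] $\pm(\widehat H-H^0)\le C\|\nu\|^{1/2}(1+H^0)^{3/4}$ and $|e|\le C\|\nu\|^{1/2}$;
\item[(b)] $H'=(\widehat H-e)/\rho$, $S'=S/\eta$ and $\iota'$ form a system, and $h'\ge\frac12(1+H/\rho)$;
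\item[(c)] for bounded operators $X$ on $\KK$ and $\beta\in\{\frac18,\frac12\}$,
$$
\|h'^{-\beta}Xh'^{-\beta}\|\le2^{2\beta}\big(\|\iota^*X\iota\|+3(3\rho)^\beta\|h^{-\beta}Xh^{-\beta}\|\big);
$$
\item[(d)] $\|h^{1/2}P^\perp\Omega^*\iota'\|\le C\|\nu\|$.
\end{itemize}
\end{lemma}

\begin{proof}
The first bound in (a) follows from the last condition in Definition \ref{def:sys}, from \eqref{eq:A1}, and from
$h^{1/4}(1+H_\rho)^{1/2}\le(1+H^0)^{3/4}$. In particular,
$$
\pm(\widehat H-H^0)\le\delta(\rho+H^0),\qquad\delta=C\|\nu\|^{1/2}.
$$
The spectrum of $H^0$ lies in $\{0\}\cup[\rho,\infty)$, and its kernel is $\iota_0V$. By the min-max principle,
$\widehat H$ has $d$ eigenvalues in $[-\delta\rho,\delta\rho]$, and its remaining spectrum lies above
$(1-2\delta)\rho$. For $w\in\mathbb D$ we have $\|(\rho+H^0)(H^0+w)^{-1}\|\le16$. Hence the series
\begin{equation}\label{eq:neumann}
(\widehat H+w)^{-1}=\sum_{l\ge0}(H^0+w)^{-1}\big(-S\cdot\phi(\sqrt\nu)(H^0+w)^{-1}\big)^l
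\end{equation}
converges with ratio $16\delta$, even after multiplication by $(\rho+H^0)^{1/2}$ on both sides.

Integration over $|w|=\rho/8$ gives the projection $P'$ for these $d$ eigenvalues, and shows that
$\|(1+H^0)^{1/2}(P'\iota_0-\iota_0)\|\le C\delta$. The map $P'\iota_0$ is equivariant and injective. By Schur's lemma the
$d$ eigenvalues coincide, and $\iota_0^*P'\iota_0$ is a number $Z=1+O(\delta)$. By (S),
$\iota'^*S\iota'=\eta T$, and $\eta=1+O(\delta)$ is real. For small $\nu_0$ we have $\eta\ge3/4$,
$H'\ge\frac12P'^\perp$, and $\rho h'\ge(1-2\delta)(\rho+H^0)\geq\frac12(\rho+H)$.

The function $x^{2\beta}$ is operator monotone, so $\|(1+H/\rho)^\beta h'^{-\beta}\|\le2^\beta$. For $x\ge1/2$ we have
\begin{equation}\label{eq:gain}
(1+x/\rho)^{-1}\le3\rho\,(1+x)^{-1}.
\end{equation}
Writing $X$ as a block matrix with respect to $P$ and $P^\perp$ now gives (c). By (c) and \eqref{eq:rho},
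$\|h'^{-1/8}S'_bh'^{-1/8}\|\le\frac43\cdot2^{1/4}\cdot\frac54<2$. This completes (b).
For (d), note that the terms $l=0$ and $l=1$ of \eqref{eq:neumann} do not contribute to
$P^\perp\Omega^*P'\iota_0$.
\end{proof}

\section{Renormalization Transformation: Kernels}
\label{sec:ker}

Let $R(\zeta)=P^\perp(H+\zeta)^{-1}$. The \emph{kernel} of a system is the family
$$
K_\ua(\zeta_1,\dots,\zeta_{k-1})=\iota^*S_{a_1}R(\zeta_1)S_{a_2}\cdots R(\zeta_{k-1})S_{a_k}\iota ,
$$
indexed by the words $\ua$ of length $k\ge2$.

\begin{definition}
$\BB$ is the Banach space of families $K=(K_\ua)$ of ${\rm End}(V)$-valued analytic functions on
$\{\re\zeta_i>-1/4\}$, which form $\Gamma$-invariant tensors in the indices $\ua$, and for which
$$
\|K\|:=\sup_{k\geq2}\ \sup_{\ua,\zeta}\ B^{1-k}\,\|K_\ua(\zeta)\|\prod_{i=1}^{k-1}(1+\re\zeta_i)^{3/4}<\infty .
$$
\end{definition}

For $x\ge1/2$ and $t>-1/4$ we have $x+t\ge(1+x)/6$ and $x+t\ge(1+t)/3$. Hence
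$\|h^{1/4}R(\zeta)\|\le4(1+\re\zeta)^{-3/4}$. Since $B\ge8$, the kernel of a system lies in $\BB$, and
\begin{equation}\label{eq:Kbound}
\|K\|\le\max_b\|h^{-1/8}P^\perp S_b\iota\|^2 .
\end{equation}

The next proposition is the central estimate. In it, $\nu$ may be complex and $K$ need not come from a system.

\begin{proposition}\label{prop:ker}
For $\nu_0$ small enough, there are bounded analytic maps $Z$, $\eta$ with values in $\{|z-1|\le1/4\}$, and
$K'$ with values in $\BB$, defined on
$\{\nu\in L^1(\rho,1):\|\nu\|<\nu_0\}\times\{K\in\BB:\|K\|<1\}$, with the following properties.
\begin{itemize}
\item[(a)] If $K$ is the kernel of a system and $\nu\ge0$, then $Z(\nu,K)$ and $\eta(\nu,K)$ are the numbers in
Lemma \ref{lem:step}, and $K'(\nu,K)$ is the kernel of the new system.
\item[(b)] $\|K'\|\le1/16$ and $K'(0,0)=0$.
\item[(c)] For $\|\nu\|\le\nu_0/2$ and $\|K\|\le1/2$ we have $\|\partial_KK'\|\le1/8$ and $\|\partial_\nu K'\|\le C$. Furthermore,
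$$
2\log\eta=-2\kappa\int_\rho^1\frac{\nu(x)}{x^2}\,dx+r,\qquad
\log Z=-\int_\rho^1\frac{\nu(x)}{x^2}\,dx+\tilde r .
$$
The remainder $r$ satisfies
$$
|r|\le C\|\nu\|(\|\nu\|+\|K\|),\qquad\|\partial_\nu r\|\le C(\|\nu\|+\|K\|),\qquad\|\partial_Kr\|\le C\|\nu\|,
$$
and so does $\tilde r$.
\end{itemize}
\end{proposition}

\begin{proof}
\underline{Step 1: Full kernels.} For a word $\ua$ of length $k\ge0$ we define $M_\ua(w_0,\dots,w_k)$. The variable $w_i$
belongs to the gap after the $i$-th letter, and $w_0$ to the gap before the first letter. We sum, over all
decompositions of $\ua$ into consecutive blocks, the ordered product of the following factors. A block consisting of one letter $b$
gives $T_b$. A longer block gives its kernel, evaluated at the variables of its inner gaps. Each gap which is not inside a block gives
$1/w_i$. For a system, the identity $(H+w)^{-1}=P/w+R(w)$ shows that
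\begin{equation}\label{eq:M}
M_\ua(w)=\iota^*(H+w_0)^{-1}S_{a_1}(H+w_1)^{-1}\cdots S_{a_k}(H+w_k)^{-1}\iota .
\end{equation}
For every $K$ with $\|K\|\le1$ we have
\begin{equation}\label{eq:Mbound}
\|M_\ua(w)\|\le\prod_{i=0}^k\beta(w_i),\qquad\beta(w):=|w|^{-1}+B(1+\re w)^{-3/4}.
\end{equation}

\medskip\noindent
\underline{Step 2: The shell.} For $w_i\in\mathbb D$ we define $\widehat M_\ua(w)$ as a sum over all ways to insert an even number of new
letters into the gaps of $\ua$ and to pair them. The two letters of a pair carry the same index, which is summed over
$\{1,\dots,m\}$. Each pair also carries a frequency $x$, which is integrated against $\nu(x)dx$. The summand is $M$ of the enlarged word.
A gap of the enlarged word lies in some gap $i$ of $\ua$. Its variable is $w_i$ plus the frequencies of all
pairs that have one letter on each side of it. For a system and $\nu\ge0$, the series \eqref{eq:neumann}, Wick's theorem and the
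pull-through formula give
\begin{equation}\label{eq:Mhat}
\widehat M_\ua(w)=\iota_0^*(\widehat H+w_0)^{-1}S_{a_1}(\widehat H+w_1)^{-1}\cdots S_{a_k}(\widehat H+w_k)^{-1}\iota_0 .
\end{equation}

To bound the sum for general $(\nu,K)$, we insert \eqref{eq:Mbound} and replace $\nu$ by $|\nu|$. All terms are then positive,
and we can apply Wick's theorem in the opposite direction. With $\Phi=\sum_b\phi_b(|\nu|^{1/2})$, the sum of the norms of all terms is at most
$$
\langle\Omega,D(w_0)\cdots D(w_k)\Omega\rangle,\qquad
D(w)=\sum_{l\ge0}\beta(w+H_\rho)\big(\Phi\,\beta(w+H_\rho)\big)^l .
$$
Let $w\in\mathbb D$ and $x\in\spec H_\rho=\{0\}\cup[\rho,\infty)$. Then $\beta(w+x)\le C(1+x)^{-3/4}$. By \eqref{eq:A1},
$$
\|\beta(w+H_\rho)^{1/2}\,\Phi\,\beta(w+H_\rho)^{1/2}\|\le C\|\nu\|^{1/2}\le1/2
$$
if $\nu_0$ is small. Hence $\|D(w)\|\le2\sup_x\beta(w+x)$. We also have $|w+x|\ge(\rho+\re w)/17$ and
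$1+\re w+x\ge\rho+\re w$. Since $B\rho^{1/4}\le1$, it follows that
$\rho\,\beta(w+x)\le22\,(1+\re w/\rho)^{-3/4}$. Therefore
\begin{equation}\label{eq:Mhatbound}
\|\widehat M_\ua(w)\|\le\prod_{i=0}^k\frac{44}\rho\Big(1+\frac{\re w_i}\rho\Big)^{-3/4}.
\end{equation}
The constant $44$ does not depend on $B$ or $\rho$. The series converges uniformly, so $\widehat M$ is analytic in $(\nu,K,w)$.

\medskip\noindent
\underline{Step 3: The new kernel.} For $F$ analytic on $\mathbb D$ put
$$
\Res F=\frac1{2\pi i}\oint_{|w'|=\rho/8}F(w')\,dw',\qquad
\Reg F(w)=F(w)-\frac1{2\pi i}\oint_{|w'|=\rho/8}\frac{F(w')}{w-w'}\,dw' ,
$$
where $|w|>\rho/8$. By the Laurent decomposition, $\Reg F$ extends analytically to $\re w>-\rho/2$. If
$|F|\le(1+\re w/\rho)^{-3/4}$, then $|\Res F|\le\rho$, and $|\Reg F|\le C_1(1+\re w/\rho)^{-3/4}$ with an absolute constant $C_1$.
The last bound is immediate for $|w|\ge\rho/4$, and follows from the maximum principle for $|w|<\rho/4$.

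By invariance, $\widehat M_\emptyset$ is a scalar and $(\widehat M_b)_b$ is a scalar function times $T$. We define $Z$, $e$ and $\eta$ by
$$
Z=\Res\widehat M_\emptyset,\qquad Ze=-\Res(w\widehat M_\emptyset),\qquad
Z\eta\,T_b=\Res_{w_0}\Res_{w_1}\widehat M_b .
$$
At $\nu=0$ these equal $1$, $0$ and $1$, for every $K$. By \eqref{eq:Mhatbound} and Cauchy's estimate we can
decrease $\nu_0$ so that $|Z-1|\le1/4$, $|\eta-1|\le1/4$ and $|e|<\rho/16$. For $k\ge2$ we set
$$
K'_\ua(\zeta)=\frac{\rho^{k-1}}{Z\eta^k}\,
\big(\Res_{w_0}\Res_{w_k}\Reg_{w_1}\cdots\Reg_{w_{k-1}}\widehat M_\ua\big)\Big|_{w_i=\rho\zeta_i-e}.
$$
For a system, $\Res(\widehat H+w)^{-1}=P'$ and $\Reg(\widehat H+w)^{-1}=P'^\perp(\widehat H+w)^{-1}$. Together with
\eqref{eq:Mhat} this proves (a).

If $\re\zeta>-1/4$ and $w=\rho\zeta-e$, then $\re w>-\rho/2$ and $1+\re w/\rho\ge(1+\re\zeta)/2$. So
\eqref{eq:Mhatbound} gives
$$
\|K'_\ua(\zeta)\|\le C_2^{k-1}\prod_{i=1}^{k-1}(1+\re\zeta_i)^{-3/4}
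$$
with an absolute constant $C_2\ge1$. We choose $B=16C_2$. Then $\|K'\|\le1/16$. The map $K'$ is bounded, and its value at each
$(\ua,\zeta)$ is analytic in $(\nu,K)$. Hence it is analytic with values in $\BB$. At $(\nu,K)=(0,0)$ we have
$\widehat M_\ua=T_{a_1}\cdots T_{a_k}/(w_0\cdots w_k)$, and $\Reg(1/w)=0$. This proves (b).

\medskip\noindent
\underline{Step 4: Derivatives.} The bounds on $\partial_KK'$ and $\partial_\nu K'$ are Cauchy's estimates. To compute
$\partial_\nu\eta$ and $\partial_\nu Z$ at $(0,0)$ we use (a) for the system $\KK=V$, $H=0$, $S=T$, whose kernel is zero. To first order in
$\sqrt\nu$,
$$
\iota'\xi=\xi\otimes\Omega-\sum_bT_b\xi\otimes a_b^*(\sqrt\nu/x)\Omega .
$$
With $I=\int\nu/x^2$ this gives $Z=1-I+O(\|\nu\|^2)$. By \eqref{eq:kappa} it also gives
$$
\eta T_a=\frac{T_a+I\sum_bT_bT_aT_b}{1+I}+O(\|\nu\|^2)=(1-\kappa I)T_a+O(\|\nu\|^2).
$$
Thus $r$ and $\tilde r$ are bounded analytic functions which vanish for $\nu=0$, and whose derivatives vanish at $(0,0)$. The
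remaining bounds follow from Cauchy's estimates.
\end{proof}

\section{Initial Step and Contractivity}
\label{sec:flow}

Given $\sigma_0>0$, let $\sigma_n=\sigma_0\rho^n$, $H_n=H^{(\sigma_n)}$ and $E_n=E^{(\sigma_n)}$. Let $\HH_n$ be the space
on which $H_n$ acts. We will show by induction that there are isometries $\iota_n:V\to\HH_n$ and numbers $z_n>0$ such that
\begin{equation}\label{eq:sysn}
\big(\HH_n,\ (H_n-E_n)/\sigma_n,\ A/z_n,\ \iota_n\big)
\end{equation}
is a system. We denote its kernel by $K_n$, and its operators $P$ and $h$ by $P_n$ and $h_n$. The \emph{running coupling} is
\begin{equation}\label{eq:y}
y_n:=\lambda^2z_n^2\,\sigma_n^{-\eps}.
\end{equation}
The substitution $\omega=\sigma_nx$ identifies $(H_{n+1}-E_n)/\sigma_n$ with the operator $\widehat H$ of
Section \ref{sec:op}, where $\nu$ is
$$
\nu_n(x)=y_n\,x^sf(\sigma_nx)^2 .
$$
As long as $\nu_n$ and $K_n$ are small, Lemma \ref{lem:step} and Proposition \ref{prop:ker} give the next system, and
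\begin{equation}\label{eq:flow}
z_{n+1}=\eta(\nu_n,K_n)z_n,\qquad y_{n+1}=\rho^{-\eps}\eta(\nu_n,K_n)^2y_n,\qquad K_{n+1}=K'(\nu_n,K_n).
\end{equation}

\begin{lemma}\label{lem:init}
For every $\delta>0$ there are $\sigma_*,\lambda_0>0$ with the following properties. We have $1/2\le f^2\le2$ on
$(0,\sigma_*]$. For $\sigma_0\in[\rho\sigma_*,\sigma_*]$ and $\lambda<\lambda_0$ there are $\iota_0,z_0$ such that
\eqref{eq:sysn} is a system for $n=0$, with $y_0\le\delta$ and $\|K_0\|\le\delta$.
\end{lemma}

\begin{proof}
Let $\Delta$ be the spectral gap of $H_\at$, with $\Delta=\infty$ if $H_\at=0$, and let $\sigma_*\le\Delta$. For $\lambda=0$ we take $z_0=1$ and
$\iota_0\xi=\xi\otimes\Omega$. Then $h_0\ge1+P_0^\perp$, $h_0\geq1+H_\at/\sigma_0$, and
$$
\|h_0^{-1/8}A_bh_0^{-1/8}\|\le1+3\|A_b\|(\sigma_0/\Delta)^{1/8},\qquad
\|h_0^{-1/8}P_0^\perp A_b\iota_0\|\le\|A_b\|(\sigma_0/\Delta)^{1/8}.
$$
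Choose $\sigma_*$ so that the first bound is at most $3/2$, the second is at most $\sqrt\delta/2$, and the condition on $f$
holds. By \eqref{eq:A1} the interaction has a form bound $O(\lambda)$ relative to $\sigma_0+H_\at+H_f$, uniformly in
$\sigma_0\in[\rho\sigma_*,\sigma_*]$. The argument of Lemma \ref{lem:step} gives a single lowest level, a gap of at least $\sigma_0/2$, and
$\iota_0$, $P_0$, $z_0$ within $O(\lambda)$ of their values at $\lambda=0$. It also shows that $h_0$ is at least $1-O(\lambda)$ times its
value at $\lambda=0$. So both norms above increase by at most $O(\lambda)$. Now use \eqref{eq:Kbound}.
\end{proof}

\begin{theorem}\label{thm:flow}
For every sufficiently small $\bar y>0$ there is an $\eps_0>0$, depending only on $\bar y$ and $T$, such that the following holds for
$0\le\eps\le\eps_0$. There are $\sigma_*,\lambda_0>0$ such that for $0<\lambda<\lambda_0$ and
$\sigma_0\in[\rho\sigma_*,\sigma_*]$, \eqref{eq:sysn} is a system for all $n$, with
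$$
y_n\le\bar y,\qquad\|K_n\|\le C\bar y,\qquad|\log(y_{n+1}/y_n)|\le1/10 .
$$
\begin{itemize}
\item[(a)] If $\eps>0$, then $(y_n,K_n)$ converges to a point $(y_*,K_*)$ which is determined by $s$ and $T$. It satisfies
$y_*=\eps/(2\kappa)+O(\eps^2)$ and $\|K_*\|=O(\eps)$.
\item[(b)] If $\eps=0$, then $y_n\sim(2\kappa\ell n)^{-1}$ and $K_n\to0$.
\end{itemize}
\end{theorem}

\begin{proof}
\underline{Step 1: Global bounds.} Let $I_n=\int_\rho^1x^{s-2}f(\sigma_nx)^2dx$. For small $\eps$ we have
$\ell/2\le I_n\le3\ell$. Also $I_n\to I_\infty=\ell(1+O(\eps))$, and $I_\infty\ge\ell$. By Proposition \ref{prop:ker},
\begin{equation}\label{eq:rec}
\log\frac{y_{n+1}}{y_n}=\eps\ell-2\kappa I_ny_n+r_n,\qquad\|K_{n+1}\|\le\tfrac18\|K_n\|+C_3y_n ,
\end{equation}
where $|r_n|\le Cy_n(y_n+\|K_n\|)$.

Let $\bar y$ be so small that $7\kappa\ell\bar y\le1/10$, and that $y_n\le\bar y$ and $\|K_n\|\le2C_3\bar y$ imply
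$\|\nu_n\|\le\nu_0/2$, $\|K_n\|\le1/2$ and $|r_n|\le\kappa\ell y_n/10$. Let $\eps_0\le\kappa\bar y/4$. In this region
$|\log(y_{n+1}/y_n)|\le1/10$, and $y_{n+1}\le y_n$ if $y_n\ge\bar y/2$. So the region is preserved. By Lemma \ref{lem:init} we can
start in it. Since $y_{n+1}\ge0.9\,y_n$, the second relation in \eqref{eq:rec} shows that
\begin{equation}\label{eq:Ky}
\|K_n\|\le2C_3y_n\qquad\text{for all large }n .
\end{equation}

If $\eps=0$, then \eqref{eq:rec} shows that $y_n$ decreases to zero. By \eqref{eq:Ky},
$y_{n+1}^{-1}-y_n^{-1}=2\kappa I_n+O(y_n)\to2\kappa\ell$. This proves (b).

\medskip\noindent
\underline{Step 2: A trapping region.} Let $\eps>0$ and $y^0=\eps/(2\kappa)$. For large $n$,
$$
\log(y_{n+1}/y_n)=\eps\ell\,\big(1-(1+\theta_n)y_n/y^0\big),\qquad|\theta_n|\le1/10 .
$$
Thus $y_n$ grows geometrically while $y_n\le\frac34y^0$, and decays geometrically while $y_n\ge\frac32y^0$. Each step changes $\log y_n$
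by at most $1/10$. Together with \eqref{eq:Ky} this shows that the orbit eventually stays in
$$
\mathcal D=\{(y,K):\ y^0/2\le y\le2y^0,\ \|K\|\le4C_3y^0\}.
$$

\medskip\noindent
\underline{Step 3: Contraction.} Let $\mathcal R$ be the map $(y_n,K_n)\mapsto(y_{n+1},K_{n+1})$ of \eqref{eq:flow} with $f$ replaced by $1$.
Take two points of $\mathcal D$ which come from systems. Let $u$ be the difference of their values of $\log y$, and $\Delta K$ the difference of
their kernels. Primes denote the same quantities for the images under $\mathcal R$. The difference of the two values of $y$ is $\hat yu$, with
$y^0/2\le\hat y\le2y^0$. By Proposition \ref{prop:ker} (c),
$$
|u'|\le(1-\eps\ell/2+C\eps^2)|u|+C\eps\|\Delta K\|,\qquad
\|\Delta K'\|\le\tfrac18\|\Delta K\|+C\eps|u| .
$$
For small $\eps_0$ the distance $|u|+\sqrt\eps\,\|\Delta K\|$ is therefore multiplied by at most $1-\eps\ell/4$.

The model with $\HH_\at=V$, $H_\at=0$ and $f=1_{(0,1]}$ follows $\mathcal R$ exactly. Fix one of its orbits. The distances between successive
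points eventually decay geometrically, so this orbit converges to a fixed point $(y_*,K_*)\in\mathcal D$. For any other model,
$\|\nu_n-y_nx^s\|\to0$. The distance $d_n$ from its orbit to the fixed orbit therefore satisfies
$d_{n+1}\le(1-\eps\ell/4)d_n+o(1)$, and so $d_n\to0$. Finally, \eqref{eq:rec} gives
$\eps\ell=2\kappa I_\infty y_*+O(\eps^2)$.
\end{proof}

In both cases of Theorem \ref{thm:flow} we have
\begin{equation}\label{eq:div}
\sum_ny_n=\infty,\qquad z_n\to0 .
\end{equation}

\section{Removal of the Infrared Cutoff}
\label{sec:ir}

We work in the setting of Theorem \ref{thm:flow}, and decrease $\bar y$ when necessary. The constants in this section do not depend on $n$,
$\eps$, $\lambda$ or the model. Let $F_n$ be the free energy of the bosons with $\omega\le\sigma_n$. On the full space $\HH$ we set
$$
L_n=H_n-E_n+F_n,\qquad L_\infty=H_\lambda-E .
$$
Operators on $\HH_n$ are identified with their tensor products with the identity. We put
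$$
\|X\|_n=\|(1+L_n/\sigma_n)^{-1/2}X(1+L_n/\sigma_n)^{-1/2}\| .
$$
Since \eqref{eq:sysn} is a system and $1+L_n/\sigma_n\ge h_n$, we have
\begin{equation}\label{eq:Abound}
\|A_b\|_n\le2z_n .
\end{equation}

\begin{lemma}\label{lem:compare}
For $i\ge0$ and $n+i\le p\le\infty$,
$$
\tfrac12(\sigma_n+L_n)\le\sigma_n+L_p\le2(\sigma_n+L_n),\qquad\|L_p-L_{n+i}\|_n\le C\rho^{i/4}\sigma_n .
$$
\end{lemma}

\begin{proof}
For $n\le p<\infty$, Lemma \ref{lem:step} (a) gives
$$
\pm(L_{p+1}-L_p)\le C\bar y^{1/2}\sigma_p^{1/4}(\sigma_p+L_p)^{3/4}
\le C\bar y^{1/2}\rho^{(p-n)/4}(\sigma_n+L_p).
$$
For small $\bar y$ the products of the factors $1\pm C\bar y^{1/2}\rho^{l/4}$, $l\ge0$, lie in $[1/2,2]$. This proves the first claim for finite
$p$, and the second follows by summation. By \eqref{eq:A1}, $L_p\to L_\infty$ as forms on the domain of $H_f^{1/2}$.
\end{proof}

If $X$ is a bounded invariant operator on $\HH_p$, then $\iota_p^*X\iota_p$ is a number. We denote it by $\langle X\rangle_p$.
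The next lemma says that invariant operators act as constants at low energy.

\begin{lemma}\label{lem:cluster}
Let $X$ be a bounded invariant operator on $\HH_p$. Then for $i\ge0$
$$
\|X-\langle X\rangle_{p+i}\|_{p+i}\le2^{1-i}\,\|h_p^{-1/2}Xh_p^{-1/2}\| .
$$
\end{lemma}

\begin{proof}
Let $d_l=\|h_l^{-1/2}(X-\langle X\rangle_l)h_l^{-1/2}\|$ for $l\ge p$. Subtracting the mean at most doubles such a norm. Apply Lemma
\ref{lem:step} (c) with $\beta=1/2$ to $X-\langle X\rangle_l$, whose compression by $\iota_l$ vanishes. This gives
$d_{l+1}\le12(3\rho)^{1/2}d_l\le d_l/2$.
\end{proof}

Let $O^p_\ua(\tau)$ be the operator \eqref{eq:O} with $H_\lambda-E$ replaced by $H_p-E_p$. It acts on $\HH_p$. Put
$W^p_\ua(\tau)=\langle O^p_\ua(\tau)\rangle_p$.

\begin{proposition}\label{prop:ir}
The limit $W_\ua(\tau)$ exists and does not depend on the minimizing sequence. For each length $k$ and each compact set of $\tau$ there is a $C$ such that
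for all $n,i\ge0$
\begin{equation}\label{eq:ir}
|W_\ua(\tau/\sigma_n)-W_\ua^{n+2i}(\tau/\sigma_n)|\le C\,2^{-i}z_n^k .
\end{equation}
\end{proposition}

\begin{proof}
All operators below are evaluated at $\tau/\sigma_n$. For $p\le\infty$ let $\widetilde O^p$ be the operator \eqref{eq:O} built with
$L_p$. Thus $\widetilde O^\infty=O_\ua$. For finite $p$ we have $\widetilde O^p=O^pe^{-|\tau|F_p/\sigma_n}$, where
$|\tau|=\sum_l\tau_l$. Put $X=O^{n+i}$. Let $n+2i\le p\le\infty$, and let $\psi$ be a unit vector with
$\langle\psi,L_p\psi\rangle\le\sigma_{n+2i}$. We claim that
\begin{equation}\label{eq:claim}
|\langle\psi,\widetilde O^p\psi\rangle-\langle X\rangle_{n+2i}|\le C\,2^{-i}z_n^k .
\end{equation}
By Lemma \ref{lem:compare}, $\langle\psi,(1+L_l/\sigma_l)\psi\rangle\le4$ for $n\le l\le n+2i$. We prove \eqref{eq:claim} in three steps.

First, by \eqref{eq:Abound}, Lemma \ref{lem:compare} and \eqref{eq:A2}, replacing one semigroup at a time gives
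$$
\|\widetilde O^p-\widetilde O^{n+i}\|_n\le C\rho^{i/4}z_n^k .
$$

Second, let $g=1+(H_{n+i}-E_{n+i})/\sigma_n$. By \eqref{eq:Abound} and Lemma \ref{lem:compare},
$\pm A_b\le4z_n(1+L_{n+i}/\sigma_n)$. Restricting this to $\HH_{n+i}\otimes\Omega$ gives $\pm A_b\le4z_ng$. Hence
\begin{equation}\label{eq:Xbound}
\|g^{-1/2}Xg^{-1/2}\|\le Cz_n^k .
\end{equation}
The operator $Q=1-e^{-|\tau|F_{n+i}/\sigma_n}$ is non-negative and commutes with $X$ and $g$. Moreover $gQ\le CL_{n+i}/\sigma_n$. Therefore
$$
|\langle\psi,(X-\widetilde O^{n+i})\psi\rangle|=|\langle\psi,XQ\psi\rangle|
\le Cz_n^k\langle\psi,L_{n+i}\psi\rangle/\sigma_n\le C\rho^iz_n^k .
$$

Third, $X$ is invariant and $h_{n+i}\ge g$. By \eqref{eq:Xbound} and Lemma \ref{lem:cluster},
$$
|\langle\psi,X\psi\rangle-\langle X\rangle_{n+2i}|\le C\,2^{-i}z_n^k .
$$
Since $\rho^{1/4}\le1/2$, these three estimates prove \eqref{eq:claim}.

Take $p=\infty$. For every $i$, all but finitely many vectors of a minimizing sequence satisfy the hypothesis on $\psi$. So
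\eqref{eq:claim} shows that $W_\ua$ exists, is independent of the sequence, and is within $C2^{-i}z_n^k$ of
$\langle X\rangle_{n+2i}$. Now take $p=n+2i$ and $\psi=\iota_p\xi\otimes\Omega$. Then $L_p\psi=0$ and
$\langle\psi,\widetilde O^p\psi\rangle=W^p_\ua$. This gives \eqref{eq:ir}.
\end{proof}

It remains to express $W^p$ through the kernel. For a system put
$$
\WW_\ua(\tau;K)=d^{-1}\tr\,\iota^*S_{a_1}e^{-\tau_1H}S_{a_2}\cdots e^{-\tau_{k-1}H}S_{a_k}\iota .
$$
By \eqref{eq:M}, the Laplace transform of this function is $d^{-1}\tr M_\ua(1,\zeta_1,\dots,\zeta_{k-1},1)$. So it depends only on the kernel $K$.
The average over $\Gamma$ in \eqref{eq:O} does not change the trace, and therefore
\begin{equation}\label{eq:WK}
W^p_\ua(\tau)=z_p^k\,\WW_\ua(\sigma_p\tau;K_p).
\end{equation}

\begin{lemma}\label{lem:cont}
The map $K\mapsto\WW_\ua(\cdot\,;K)$ extends to the closure in $\BB$ of the set of kernels of systems. It is continuous with respect to locally
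uniform convergence in $\tau$, and $\WW_\ua(\tau;0)=d^{-1}\tr(T_{a_1}\cdots T_{a_k})$.
\end{lemma}

\begin{proof}
For $\re t>0$ we have $\|h^{1/4}e^{-tH}\|\le C(1+(\re t)^{-1/4})$. So the functions $\WW_\ua$ are analytic for $\re\tau_i>0$ and bounded by
$C\prod_i(1+(\re\tau_i)^{-1/4})$, uniformly over all systems. They form a normal family. If the kernels converge, then so do the Laplace transforms.
By dominated convergence all limit functions have the same Laplace transform, and hence they coincide. The kernel $0$ belongs to the system
$\KK=V$, $H=0$.
\end{proof}

\section{Proving the Main Theorem}
\label{sec:proof}

\noindent{\it Proof of Theorem \ref{thm:main}.}
Choose $\bar y$, $\eps_0$, $\sigma_*$ and $\lambda_0$ as in Theorem \ref{thm:flow} and Section \ref{sec:ir}.

\medskip\noindent
(i) The existence of $W_\ua$ is part of Proposition \ref{prop:ir}. By \eqref{eq:Abound} and Lemma \ref{lem:compare},
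\begin{equation}\label{eq:Afull}
\pm A_b\le4z_n(1+L_\infty/\sigma_n).
\end{equation}
Hence $\mm\le4\sqrt m\,z_n$ for all $n$, and $\mm=0$ by \eqref{eq:div}.

To exclude a ground state, let $\psi\in\HH_{n_0}$. For $n\ge n_0$ we regard $\psi$ as a vector of $\HH_n$, or of $\HH$, with all further modes in the vacuum.
Put $p_n=\|P_n\psi\|$ and $q_n=\|h_n^{-1/2}P_n^\perp\psi\|$. Let $Z_n=Z(\nu_n,K_n)$. For small $\bar y$, Proposition \ref{prop:ker} (c) gives
$1-Cy_n\le Z_n\le1-\ell y_n/4$. We have $\iota_n^*\Omega^*\iota_{n+1}=Z_n^{1/2}$. Together with Lemma \ref{lem:step} (d) this gives
$$
p_{n+1}\le(1-\ell y_n/8)\,p_n+C_4y_nq_n .
$$
Split $\psi$ into $P_n\psi$ and $P_n^\perp\psi$. By Lemma \ref{lem:step} (b) and \eqref{eq:gain},
$$
q_{n+1}\le(1-Z_n)^{1/2}p_n+(6\rho)^{1/2}q_n\le Cy_n^{1/2}p_n+q_n/8 .
$$
Since $y_{n+1}\le1.2\,y_n$, it follows for small $\bar y$ that
$$
p_{n+1}+4C_4y_{n+1}q_{n+1}\le(1-\ell y_n/16)\,(p_n+4C_4y_nq_n).
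$$
By \eqref{eq:div}, $p_n\to0$, and then also $q_n\to0$. Suppose $L_\infty\Psi=0$ and $\|\Psi\|=1$. By Lemma \ref{lem:compare},
$$
|\langle\Psi,\psi\rangle|^2\le\langle\Psi,(1+L_n/\sigma_n)\Psi\rangle\,(p_n^2+q_n^2)\le2(p_n^2+q_n^2)\to0 .
$$
The vectors $\psi$ are dense in $\HH$, so this is impossible.

\medskip\noindent
(ii) Put $G_R(\tau)=\lambda^kR^{k\eps/2}W_\ua(R\tau)$. By \eqref{eq:y}, \eqref{eq:ir} and \eqref{eq:WK},
\begin{equation}\label{eq:final}
\big|G_{1/\sigma_n}(\tau)-y_{n+2i}^{k/2}\,\rho^{ik\eps}\,\WW_\ua(\rho^{2i}\tau;K_{n+2i})\big|\le C\,2^{-i}y_n^{k/2}.
\end{equation}
Let $n\to\infty$ and then $i\to\infty$. By Theorem \ref{thm:flow} (a) and Lemma \ref{lem:cont}, $G_{1/\sigma_n}$ converges locally uniformly to
$$
W^*_\ua(\tau):=\lim_{i\to\infty}y_*^{k/2}\,\rho^{ik\eps}\,\WW_\ua(\rho^{2i}\tau;K_*).
$$
This function is determined by the fixed point. In particular it is the same for all $\sigma_0\in[\rho\sigma_*,\sigma_*]$.

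We have $G_{cR}(\tau)=c^{k\eps/2}G_R(c\tau)$. Comparing $\sigma_0=\sigma_*$ with $\sigma_0=\sigma_*/c$ gives
$W^*_\ua(\tau)=c^{k\eps/2}W^*_\ua(c\tau)$ for $1\le c\le1/\rho$, and hence for all $c>0$. Every large $R$ is of the form
$c/\sigma_n$ with $1\le c\le1/\rho$. So $G_R\to W^*_\ua$ locally uniformly as $R\to\infty$.

In the limit $n\to\infty$, \eqref{eq:final} becomes
$$
\big|y_*^{-k/2}W^*_\ua(\tau)-\rho^{ik\eps}\,\WW_\ua(\rho^{2i}\tau;K_*)\big|\le C\,2^{-i},
$$
with $C$ independent of $\eps$. Let $\eps\to0$ and then $i\to\infty$. Since $K_*\to0$ and $y_*\sim\eps/(2\kappa)$, we obtain
\eqref{eq:epszero}.

Finally, fix $\tau=(1,1,1)$. By \eqref{eq:epszero}, $(2\kappa/\eps)^2\sum_{a,b}W^*_{aabb}(\tau)$ tends to $1$ as $\eps\to0$. The corresponding sum
over pairings of products of two-point functions tends to
$$
1+2\sum_{a,b}(d^{-1}\tr T_aT_b)^2>1 .
$$
After decreasing $\eps_0$, the two differ for all $0<\eps\le\eps_0$.

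\medskip\noindent
(iii) For $\eps=0$ we have $K_n\to0$, $y_{n+2i}/y_n\to1$ and $y_n\sim(2\kappa\log(1/\sigma_n))^{-1}$. Divide \eqref{eq:final} by
$y_n^{k/2}$, let $n\to\infty$ and then $i\to\infty$, and use Lemma \ref{lem:cont}. This proves the claim along $R=1/\sigma_n$. The convergence is
locally uniform in $\tau$ and the limit does not depend on $\tau$. So the claim holds along all $R$.

\medskip\noindent
(iv) By \eqref{eq:y} and Theorem \ref{thm:flow} (a), $\sigma_n/z_n$ is bounded above and below by constants times $\sigma_n^{(1+s)/2}$. By
\eqref{eq:Afull} there is a $C$ such that $L_\infty-h\,e\cdot A\ge-\sigma_n$ whenever $Chz_n\le\sigma_n$. The largest such $n$ gives the upper bound.

The matrix $e\cdot T$ is nonzero and traceless, so it has an eigenvalue $t>0$. Let $\xi$ be a unit eigenvector. In the state
$\iota_n\xi\otimes\Omega$, the expectation of $L_\infty$ is at most $\sigma_n$ by Lemma \ref{lem:compare}, and that of $e\cdot A$ is $tz_n$.
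The smallest $n$ with $htz_n\ge2\sigma_n$ gives the lower bound.
\qed

\section*{Appendix: Elementary Estimates}

The standard bounds on creation and annihilation operators, see \cite[Appendix A]{HH11}, and interpolation give
\begin{equation}\label{eq:A1}
\|(1+H_f)^{-1/4}\phi_b(u)(1+H_f)^{-1/4}\|\le\|\phi_b(u)(1+H_f)^{-1/2}\|\le2\|\omega^{-1/2}u\|+\|u\| .
\end{equation}
For $u$ supported in $(\rho,1)$ the right side is at most $3\rho^{-1/2}\|u\|$. For $u=v1_{(0,\sigma]}$ it tends to zero with $\sigma$.

Let $L_0,L,L'$ be non-negative self-adjoint operators, and put $D=(1+L_0)^{1/2}$. Suppose that $1+L$ and $1+L'$ lie between $D^2/2$ and $2D^2$, and
that $\pm(L-L')\le\delta D^2$, in the sense of forms. Then for $\tau$ in a compact subset of $(0,\infty)$
\begin{equation}\label{eq:A2}
\|De^{-\tau L}D\|\le C,\qquad\|D(e^{-\tau L}-e^{-\tau L'})D\|\le C\delta .
\end{equation}
To see this, write the semigroups as Cauchy integrals of $e^{-\tau z}$ times the resolvents, over the curve at distance one from $[0,\infty)$. On this
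curve $\|D(L-z)^{-1}D\|\le C(1+|z|)$, and the same holds for $L'$. By the resolvent identity the difference of the two is at most
$C\delta(1+|z|)^2$. Both bounds are integrable against $|e^{-\tau z}|$.

\end{document}
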